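# A non-abelian Mermin–Wagner theorem: exponential decay at every positive temperature in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider any two-dimensional lattice system with bounded finite-range interactions and a compact connected semisimple symmetry group, such as SU(2). We prove that correlations of non-singlet observables decay exponentially at every positive temperature, uniformly in the volume and the boundary conditions. The theorem covers quantum spins, lattice fermions and classical spins. In particular, it proves the quantum version of Polyakov's conjecture for the Heisenberg ferromagnet and antiferromagnet of every spin, for the Hubbard model, and for O(n)-invariant quantum spin systems with any n ≥ 3. No correlation inequality, reflection positivity or sign condition is used.

## 1. Introduction

### Previous results

A continuous symmetry cannot be broken in two dimensions at positive temperature [MW]. For an abelian symmetry, correlations may still decay as a power law [FS]. For a non-abelian symmetry they are predicted to decay exponentially at all temperatures. This prediction is due to Polyakov [P] for classical spins; see [CHN] for quantum magnets.

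For the quantum Heisenberg and Hubbard models at low temperature, the best bounds I know are power laws with an exponent of order $1/\beta$. They are due to Koma and Tasaki [KT] and to Benassi, Fröhlich and Ueltschi [BFU], following McBryan and Spencer [MS].

Björnberg and Ryan [BR] studied the O(n)-invariant Hamiltonian
$$-\sum_{x\sim y}\big(uT_{xy}+(1-u)Q_{xy}\big).\tag{1.1}$$
Here $T$ is the transposition on $\mathbb C^n\otimes\mathbb C^n$ and $Q$ is the projection onto $\sum_a|a,a\rangle$. They proved exponential decay in any dimension for large $n$ and $u\in[0,\frac12]$. In two dimensions they suggested that $n=3$ might suffice for all $u\in[0,1]$, and they predicted exponential decay for the spin-½ Heisenberg models.

For the classical nearest-neighbour O(N) ferromagnet, Polyakov's conjecture was recently proved by OpenAI [OAI] and independently by Ding, Huang and Yang [DHY]. Both proofs use ferromagnetic cluster representations. Even for this model, arbitrary boundary conditions were left open [DHY, Remark 1.3]. For the classical $\mathbb{RP}^2$ model, Oshikawa [Os] obtained faster-than-power-law decay.

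### The theorem

Let $G$ be a compact connected semisimple Lie group. We use the maximum norm on $\mathbb Z^2$ and write $\Lambda_r(x)=\{y:|y-x|\le r\}$. All but finitely many sites are trivial. We allow three kinds of system.

* **Quantum spins.** Site $x$ carries a unitary representation of $G$ of dimension at most $n$. The algebra $\mathcal A_X$ consists of the operators supported in $X$.
* **Fermions.** Site $x$ carries a Fock space of dimension at most $n$, on which $G$ acts by even unitaries. The algebra $\mathcal A_X$ consists of the even operators supported in $X$.
* **Classical spins.** Site $x$ carries a compact manifold with a smooth $G$-action and an invariant probability measure. The algebra $\mathcal A_X$ consists of the bounded measurable functions of the spins in $X$.

For $U:\mathbb Z^2\to G$, let $\alpha_U$ be the automorphism that rotates site $x$ by $U(x)$. Elements of $G$ are identified with constant maps.

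Let $H=\sum_xh_x$ be a finite sum, where $h_x\in\mathcal A_{\Lambda_R(x)}$ is self-adjoint, $G$-invariant, and satisfies $\|h_x\|\le J$. In the classical case we also require that $h_x$ is smooth, and that its derivatives of order at most five along the on-site generators of $G$ are bounded by $J$. The inverse temperature is absorbed into $H$, and we assume $J\ge2$.

**Theorem 1.** *There are constants $C_0,C_1$, depending only on $G,R,n$, such that the following holds with $\ell=\lceil\exp(J^{C_0})\rceil$. Let $X,Y\subset\mathbb Z^2$ be finite, let $H_Y\in\mathcal A_Y$ be any self-adjoint element, and let $\langle\cdot\rangle$ be the Gibbs state with weight $e^{-H-H_Y}$. Then for all $O\in\mathcal A_X$, $P\in\mathcal A_Y$ and $U\in G$,*
$$\big|\langle OP\rangle-\langle\alpha_U(O)P\rangle\big|\le C_1|X|\,\|O\|\,\|P\|\;e^{-\operatorname{dist}(X,Y)/\ell}.$$
*In particular, if $\int_G\alpha_U(O)\,dU=0$, then $|\langle OP\rangle|$ obeys this bound. The same holds when $O$ and $P$ are inserted at different imaginary times.*

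The term $H_Y$ has arbitrary norm and need not be invariant, so it represents an arbitrary boundary condition. The bound is uniform in the volume and passes to infinite-volume limits.

**Corollary 2.** *At every $\beta<\infty$, the following decay exponentially in two dimensions, with correlation length at most $\exp(C(1+\beta)^C)$.*

1. *Spin correlations of quantum Heisenberg models of any spin, with bounded finite-range couplings of arbitrary signs.*
2. *Spin correlations of (1.1) for $n\ge3$ and $u\in[0,1]$, and for $n=2$ and $u\in\{0,1\}$. The same holds for connection probabilities in the associated random loop models.*
3. *Spin correlations of the Hubbard model, for any interaction strength and chemical potential.*
4. *Order-parameter correlations of the classical O(N) and $\mathbb{RP}^{N-1}$ models ($N\ge3$), the $\mathbb{CP}^{N-1}$ models ($N\ge2$), and the principal chiral models with semisimple group. The order parameter induced by any boundary condition also decays exponentially in the distance to the boundary.*

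*Proof.* In each case the observable has zero $G$-average. In item 2, SO(n) acts irreducibly on $\mathbb C^n$ for $n\ge3$, so traceless one-site operators average to zero. For $n=2$, let SU(2) act by its defining representation, conjugated on one sublattice when $u=0$. The loop connection probability equals $12/(n^2-1)$ times the $S^{(3)}$ correlation [U, Theorem 3.3]. ∎

Theorem 1 is false for $G=\mathrm U(1)$, by [FS]. It makes no claim about singlet correlations. The logarithm of the correlation length is predicted to be linear in $\beta$; we obtain a polynomial bound.

### Method

Section 3 shows that, in any approximate local equilibrium state, the current averaged over scale $L$ is $o(1/L)$. The mechanism is a fourth-order Ward identity, summed over many scales and completed to a square. It appears in [OAI] for the classical O(3) model; local Ward identities go back at least to [AS]. We develop a noncommutative version using the filter of Hastings [H].

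The remaining steps replace conditioning and correlation inequalities. Section 4 gives a substitute for conditional expectations in quantum systems. Its key point is that the absolute value of an approximate equilibrium functional is again one. Section 5 improves the logarithmic gain to a power. Section 6 obtains exponential decay by expanding a random gauge transformation.

## 2. Notation and locality

Every element of $G$ lies in a maximal torus, which is generated by its simple coroots. It is therefore a product of $\operatorname{rank}G$ elements, each in the image of a conjugate of one of finitely many homomorphisms $\mathrm{SU}(2)\to G$. So **it suffices to treat $G=\mathrm{SU}(2)$**.

The letters $C,c$ denote positive constants that may change from line to line. They always lie between $J^{-k}$ and $J^k$ for some $k=k(R,n)$. "Large" means at least $e^C$.

Identify $\mathfrak{su}(2)$ with $(\mathbb R^3,\times)$, with basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$. Let $D_x^a$ be the derivations generating rotations at $x$. In the quantum cases, which include fermions, $D_x^a=-i[Q_x^a,\cdot\,]$ with $\|Q_x^a\|\le n$. For $f:\mathbb Z^2\to\mathbb R^3$ put $D_f=\sum_xf(x)\cdot D_x$, so that $[D_f,D_g]=D_{f\times g}$. Write $T\circ T'=\frac12(TT'+T'T)$.

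An edge is a pair $e=(x,\mu)$ with $\mu\in\{1,2\}$, and it is located at $x$. Put $f(e)=f(x)$ and $\nabla f(e)=f(x+\hat\mu)-f(x)$. A *form* is an $\mathbb R^3$-valued function on edges.

**Currents.** By invariance, $D_fh_x=\sum_y(f(y)-f(x))\cdot D_yh_x$. Expanding $f(y)-f(x)$ along a fixed shortest lattice path gives
$$D_fH=j(\nabla f),\qquad j(A)=\sum_eA(e)\cdot j_e .$$
The components of $j_e$ lie in $\mathcal A_{\Lambda_{2R}(e)}$ and have norm at most $C$. For constant $v$ we have $D_vj(A)=j(v\times A)$.

**The filter.** For $u\in[0,1]$ let
$$\hat k_u(\omega)=\frac1\omega\Big(\frac{2e^{(1-u)\omega}}{1+e^\omega}-1\Big).$$
This function is holomorphic for $|\operatorname{Im}\omega|<\pi$. It is $O(1/(1+|\omega|))$ on $|\operatorname{Im}\omega|\le2$, uniformly in $u$. By Paley–Wiener and Cauchy–Schwarz,
$$\hat k_u(\omega)=\int k_u(t)e^{i\omega t}dt,\qquad\int|k_u(t)|e^{|t|}dt\le C.\tag{2.1}$$

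In the quantum cases let $\tau_tT=e^{itH}Te^{-itH}$ and $\Phi(T)=2\int k_0(t)\tau_tT\,dt$. Thus $\Phi$ multiplies an eigenoperator of $[H,\cdot\,]$ with eigenvalue $\omega$ by $2\tanh(\omega/2)/\omega$. In the classical case let $\Phi$ be the identity. Define the self-adjoint elements
$$I_e=\Phi(j_e),\qquad I(A)=\Phi(j(A)),\qquad s_x^a=\Phi(D_x^aH),\qquad s_f=\Phi(D_fH)=I(\nabla f).$$
Since $\Phi$ commutes with global rotations, $D_vI(A)=I(v\times A)$.

**Locality.** We use the Lieb–Robinson bound [LR, NSY] in the following form. For $T\in\mathcal A_{\Lambda_{2R}(x)}$ and $m\ge2R$, there is $T_m(t)\in\mathcal A_{\Lambda_m(x)}$ with
$$\|T_m(t)\|\le\|T\|,\qquad\|\tau_tT-T_m(t)\|\le C\|T\|e^{C|t|-cm}.\tag{2.2}$$

Write $T=\mathcal O_x(M)$ if $T=\sum_{m\ge0}T_m$ with $T_m\in\mathcal A_{\Lambda_m(x)}$ and $\|T_m\|\le CMe^{-cm}$. By (2.1) and (2.2), $I_e=\mathcal O_e(1)$. Since algebras of disjoint sets commute,
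$$[\mathcal O_x(M),\mathcal O_y(M')]=\mathcal O_x(MM'e^{-c|x-y|}).$$
Let $E_f=i[s_f,\cdot\,]$. It follows that
$$D_f\mathcal O_x(1)=\mathcal O_x\Big(\sum_y|f(y)|e^{-c|x-y|}\Big),\qquad E_f\mathcal O_x(1)=\mathcal O_x\Big(\sum_e|\nabla f(e)|e^{-c|x-e|}\Big).\tag{2.3}$$
We say that $\sum_x\mathcal O_x(M_x)$ has *mass* at most $\sum_xM_x$. Its norm is at most $C$ times this number.

In $D_fI_e$, split $f=f(e)+(f-f(e))$ and expand the second part along shortest paths from $e$. This gives
$$D_fI(B)=I(f\times B)+q(\nabla f,B),\tag{2.4}$$
where
$$q(A,B)=\sum_{e',e,a,b}A^b(e')B^a(e)\,q^{ba}_{e'e},\qquad q^{ba}_{e'e}=\mathcal O_e(e^{-c|e-e'|}).$$
The element $q^{ba}_{e'e}$ is a signed sum of terms $D^b_yI^a_e$, so it transforms as a 2-tensor under global rotations. The mass of $q(A,B)$ is at most $C\|A\|_2\|B\|_2$, and also at most $C\|A\|_1\|B\|_\infty$.

In the classical case $E_f=0$. We apply (2.3) there only to linear combinations of derivatives of the $h_x$ of order at most four, for which it is immediate.

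## 3. Currents are small in local equilibrium

**Proposition 3.** *Let $L$ be large and $\delta=(\log L)^{-1/2}$. Let $\sigma$ be a positive linear functional with $\sigma(1)\le1$ such that*
$$|\sigma(D_x^aT)-\sigma(s_x^a\circ T)|\le L^{-20}\|T\|\tag{3.1}$$
*for all $x\in\Lambda_{10L}(z)$, all $a$, and all $T$ (smooth, in the classical case). Let $b$ be a real function on edges, supported in $\Lambda_L(z)$, with $|\nabla^kb|\le CL^{-1-k}$ for $k=0,1,2$. Then*
$$|\sigma(I(b\,\mathbf e_3))|\le C\delta .$$

*Proof.* We use (3.1) as the integration by parts formula $\sigma(D_fT)=\sigma(s_f\circ T)$. In every use, $\|f\|_1\le CL^2$ and $\|T\|\le CL^3$. The resulting identities are summed with coefficients of total size at most $CL^2$. The accumulated error is at most $CL^{-13}$, which is smaller than all the bounds we need, so we omit it.

Let $L^{1/3}\le r\le L$.

* A *function of scale $r$* is supported in a subset of $\Lambda_{4L}(z)$ of diameter at most $Cr$, and satisfies $|\nabla^kf|\le Cr^{-k}$ for $k\le2$.
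* A *form of scale $r$* is supported in a subset of $\Lambda_{5L}(z)$ of diameter at most $Cr$, and satisfies $|\nabla^kA|\le Cr^{-1-k}$ for $k\le1$.

If $f$ has scale $r$, so do the forms $\nabla f$ and $W_f:=\nabla f\times f$. By (2.4),
$$D_fs_f=-I(W_f)+q(\nabla f,\nabla f).\tag{3.2}$$
If $f$ takes its values in a line through the origin, then $W_f=0$.

**Step 1: a Mermin–Wagner estimate.** Let $x\in\Lambda_{5L}(z)$, let $T=\mathcal O_x(1)$, and let $v$ be a unit vector. Put
$$f(y)=\Big(1-\frac{\log(1+|y-x|)}{\log L}\Big)_+v.$$
Then $\sigma(s_f^2)=\sigma(D_fs_f)\le C\|\nabla f\|_2^2\le C\delta^2$. Hence $|\sigma(D_fT)|=|\sigma(s_f\circ T)|\le C\delta$. By (2.3), $\|D_fT-D_vT\|\le C\delta^2$, so $|\sigma(D_vT)|\le C\delta$.

This has two consequences. First, comparing $g$ with the constant $g(x)$ gives
$$|\sigma(D_gT)|\le C\delta\qquad\text{for every function $g$ of scale at least $L^{1/3}$.}\tag{3.3}$$
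Second, integrating along one-parameter subgroups gives $|\sigma(\alpha_UT)-\sigma(T)|\le C\delta$ for $U\in G$. Averaging over $U$, we obtain for $e\in\Lambda_{5L}(z)$
$$\sigma(q^{ba}_{e'e})=\kappa_{e'e}\mathbf 1_{a=b}+O(\delta e^{-c|e-e'|}),\qquad\kappa_{e'e}=\tfrac13\sum_a\sigma(q^{aa}_{e'e}).\tag{3.4}$$
Put $\kappa(A,B)=\sum\kappa_{e'e}A(e')\cdot B(e)$. We need neither symmetry nor positivity of $\kappa$.

**Step 2: integrating by parts twice.** Define
$$\Xi_f=s_f^2-D_fs_f=s_f^2+I(W_f)-q(\nabla f,\nabla f).\tag{3.5}$$
Two integrations by parts give
$$\sigma(D_f^2T)=\sigma(s_f\circ(s_f\circ T))-\sigma((D_fs_f)\circ T).$$
Also $s_f\circ(s_f\circ T)=s_f^2\circ T+\frac14E_f^2T$. Therefore
$$\sigma(\Xi_f\circ T)=\sigma(D_f^2T)-\tfrac14\sigma(E_f^2T).\tag{3.6}$$
Take $T=s_g^2$, use the Leibniz rule, and integrate by parts once more:
$$\sigma(\Xi_f\circ s_g^2)=2\sigma\big((D_fs_g)^2\big)+2\sigma(D_gD_f^2s_g)-\tfrac12\sigma\big((E_fs_g)^2\big)-\tfrac12\sigma(s_g\circ E_f^2s_g).\tag{3.7}$$

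**Step 3: an a priori bound.** We claim that
$$\sigma(I(A)^2)\le C\qquad\text{for every form $A$ of scale $r$.}\tag{3.8}$$
By linearity and cyclic symmetry of the axes, we may assume that $A(x,\nu)=r^{-1}\phi(x)\mathbf 1_{\nu=\mu}\mathbf e_3$. Choose a real function $\eta$ such that $\nabla\eta(x,\nu)=r^{-1}\mathbf 1_{\nu=\mu}$ on $\operatorname{supp}\phi$. We can take it supported within distance $2r$ of that set, with $|\eta|\le C$ and $|\nabla\eta|\le C/r$.

Put $f=\phi\mathbf e_1$ and $g=\eta\mathbf e_2$. Then
$$D_fs_g=I(A)+q(\nabla f,\nabla g),$$
and the last term has norm at most $C$. So it suffices to bound the first term on the right of (3.7).

Since $W_f=0$, we have $\|D_fs_f\|\le C$. Thus $\sigma(s_f^4)=\sigma(D_f(s_f^3))\le C\sigma(s_f^4)^{1/2}$, which gives $\sigma(s_f^4)\le C$. The same holds for $g$. Hence the left side of (3.7) is bounded.

Since $g\times(f\times A)=0$, formula (2.4) gives
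$$D_gD_f^2s_g=q(\nabla g,f\times A)+D_gq(\nabla f,A)+D_gD_fq(\nabla f,\nabla g).$$
By (2.3), this has norm at most $C$, and so do $E_fs_g$ and $E_f^2s_g$. This proves (3.8).

**Step 4: reproducing a current at each smaller scale.** Fix smooth maps $F_{\mu a}:\mathbb R^2\to\mathbb R^3$, supported in $[-1,1]^2$, with
$$\int\partial_\nu F_{\mu a}\times F_{\mu a}=\mathbf 1_{\nu=\mu}\,\mathbf e_a .$$
For $a=3$, take $\phi\mathbf e_1+\eta\mathbf e_2$ with $\int\phi=-\frac12$ and $\eta(\xi)=\xi_\mu$ near $\operatorname{supp}\phi$. The other cases follow by cyclic permutation. This is the essential use of noncommutativity of the group.

Let $\psi$ be a function of scale $L$ supported in $\Lambda_{3L}(z)$, and put $A=\nabla\psi$. Let $\mathcal R$ be the set of powers of two in $[L^{1/3},L^{2/3}]$. For $r\in\mathcal R$, consider the family of functions and coefficients
$$f=F_{\mu a}\big((\cdot-w)/r\big),\qquad c_f=A^a(w,\mu)/r,$$
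indexed by $(w,\mu,a)$. Put $\Xi^{(r)}=\sum_fc_f\Xi_f$. We have $|c_f|\le C/(rL)$ and $\sum_f|c_f|\le CL/r$. A Riemann sum gives
$$\sum_fc_fW_f=A+O\big(L^{-1}(r/L+1/r)\big)=A+O(L^{-4/3}).\tag{3.9}$$

Now let $r\le r'\le L$, let $g$ be a function of scale $r'$, and let $B\in\{\nabla g,W_g\}$. Put $\theta=\delta+r/r'$. We claim that
$$\begin{aligned}\sigma(\Xi^{(r)}\circ I(B))&=\kappa(A,B)+O(\theta r'/L),\\ \sigma(\Xi^{(r)}\circ q(\nabla g,\nabla g))&=O(\theta r'/L),\\ \sigma(\Xi^{(r)}\circ s_g^2)&=O(\theta r'/L).\end{aligned}\tag{3.10}$$

Apply (3.6) to each $f$. The functions $f$ supported at distance more than $r'$ from $\operatorname{supp}g$ contribute $O(L^{10}e^{-cr'})$ by (2.3). Their contribution to $\sum c_f\kappa(W_f,B)$ is equally small. The remaining functions satisfy $\sum|c_f|\le Cr'^2/(rL)$. Hence **we may discard any term that is $O(\theta r/r')$ for each $f$.**

We have $\|f\|_1\le Cr^2$, $\|\nabla f\|_1\le Cr$, $\|\nabla f\|_\infty\le C/r$ and $\|B\|_\infty\le C/r'$. So (2.3) gives the following bounds.

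| Element | Mass at most |
|---|---|
| $q(\nabla f,B)$, $\ D_fq(\nabla f,B)$, $\ q(\nabla f,f\times B)$, $\ E_fI(B)$ | $Cr/r'$ |
| $E_f^2I(B)$, $\ E_f^2q(\nabla g,\nabla g)$ | $C/r'$ |
| $D_f^2q(\nabla g,\nabla g)$ | $C(r/r')^2$ |

Note that $1/r\le\delta$, and that $\sigma(s_g^2)\le C$ by (3.8). So all terms containing $E_f$ in (3.6) and (3.7) can be discarded. The second line of (3.10) now follows from the last row of the table.

For the other two lines, apply (2.4) twice:
$$\sum_fc_fD_f^2I(B)=I(\tilde B)+\sum_fc_f\big[q(\nabla f,f\times B)+D_fq(\nabla f,B)\big],\tag{3.11}$$
where $\tilde B=\sum_fc_f\,f\times(f\times B)$. We can write $\tilde B(x,\nu)=M(x)B(x,\nu)$, with the matrix
$$M(x)=r^{-1}\sum_{y,\mu,a}A^a(x-y,\mu)\,\big(F_{\mu a}(y/r)\times\big)^2.$$
It satisfies $|M|\le Cr/L$ and $|\nabla M|\le Cr/L^2$. Thus $(L/r)\tilde B$ is a form of scale $r'$, and (3.8) gives
$$\sigma(I(\tilde B)^2)^{1/2}\le Cr/L\le C\theta r'/L.\tag{3.12}$$

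To prove the first line of (3.10), apply $\sigma$ to (3.11). The term $I(\tilde B)$ is controlled by (3.12). The terms $D_fq(\nabla f,B)$ can be discarded by (3.3). By (3.4),
$$\begin{aligned}\sigma(q(\nabla f,f\times B))&=\sum_{e',e}\kappa_{e'e}\big(\nabla f(e')\times f(e)\big)\cdot B(e)+O(\delta r/r')\\&=\kappa(W_f,B)+O(\delta r/r').\end{aligned}$$
Here replacing $f(e)$ by $f(e')$ costs $O(1/r')$. Summing over $f$ and using (3.9) proves the first line.

To prove the third line, use (3.7). The form $(r'/r)f\times\nabla g$ has scale $r$. Hence (2.4) and (3.8) give $\sigma((D_fs_g)^2)\le C(r/r')^2$, which can be discarded. It remains to apply $\sigma(D_g\,\cdot\,)$ to (3.11) with $B=\nabla g$. The first term is $\sigma(s_g\circ I(\tilde B))$, which is controlled by (3.12). The other terms can be discarded by (3.3). This proves (3.10).

**Step 5: the square.** By (3.5) and (3.10),
$$\sigma(\Xi^{(r)}\circ\Xi_g)=\kappa(A,W_g)+O(\theta r'/L).$$
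Sum this over the family of scale $r'\in\mathcal R$ and use (3.9):
$$\sigma(\Xi^{(r)}\circ\Xi^{(r')})=\kappa(A,A)+O(\delta+r/r')\qquad(r\le r').$$
Let $\Xi$ be the average of $\Xi^{(r)}$ over $r\in\mathcal R$. Since $|\mathcal R|\ge c\log L$,
$$\sigma(\Xi^2)=\kappa(A,A)+O(\delta).$$
The first line of (3.10), with $g=\psi$, $B=A$ and $r'=L$, gives
$$\sigma(\Xi\circ s_\psi)=\kappa(A,A)+O(\delta).$$
By (3.2) and (3.4),
$$\sigma(s_\psi^2)=\kappa(A,A)-\sigma(I(W_\psi))+O(\delta).$$
The unknown quantity $\kappa(A,A)$ now cancels:
$$0\le\sigma\big((\Xi-s_\psi)^2\big)=-\sigma(I(W_\psi))+O(\delta).\tag{3.13}$$

Finally, we may assume that $b$ lives on edges of one direction $\mu$. Let $\phi(x)=Lb(x,\mu)$. Let $\eta$ be a smooth cutoff of $(x-z)_\mu/L$, equal to it on $\Lambda_{2L}(z)$ and supported in $\Lambda_{3L}(z)$. For $\psi=\phi\mathbf e_1\pm\eta\mathbf e_2$,
$$W_\psi=\pm(\eta\nabla\phi-\phi\nabla\eta)\mathbf e_3=\pm\big(\nabla(\phi\eta)-2b-\nabla\phi\,\nabla\eta\big)\mathbf e_3 .$$
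The gradient term contributes nothing to $\sigma(I(W_\psi))$, by integration by parts with $T=1$. The last term contributes $O(1/L)$, by (3.8). Using both signs in (3.13) proves the proposition. ∎

## 4. A substitute for conditioning

In this section and the next, $K=\sum_xK_x+K_Y$ is a second Hamiltonian, which need not be invariant. We assume $K_x\in\mathcal A_{\Lambda_R(x)}$, $\|K_x\|\le J$ and $K_Y\in\mathcal A_Y$. In the classical case the $K_x$ are smooth. All regions denoted by $\Omega$ or $\Omega_i$ are disjoint from $Y$.

In the quantum cases, define for $1\ge u_1\ge\dots\ge u_k\ge0$
$$\langle T_1(u_1)\cdots T_k(u_k)\rangle_K=\frac{\operatorname{Tr}\big(e^{-(1-u_1)K}T_1e^{-(u_1-u_2)K}\cdots T_ke^{-u_kK}\big)}{\operatorname{Tr}e^{-K}}.$$
For other orders of the times, first sort the factors, keeping the written order at equal times. By Hölder's inequality for Schatten norms, this expression has modulus at most $\prod\|T_i\|$.

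Write $\overline T=\int_0^1T(u)\,du$. A *word in $\Omega$* is a finite product of symbols $T(u)$ or $\overline T$ with $T\in\mathcal A_\Omega$. It is *contractive* if each $\|T\|\le1$. For a word $\mathcal W$ in $\Omega^c$, put
$$\|\mathcal W\|_\Omega=\sup\big\{|\langle\mathcal U\mathcal W\rangle_K|:\mathcal U\text{ a contractive word in }\Omega\big\}.$$
For $V\in\mathcal A_\Omega$, let $[V]_\Omega$ be the least constant such that
$$|\langle\overline V\,\mathcal W\rangle_K|\le[V]_\Omega\,\|\mathcal W\|_\Omega\qquad\text{for all words $\mathcal W$ in $\Omega^c$.}$$

In the classical case, times and bars are ignored. There $[V]_\Omega$ is the sup norm of the conditional expectation of $V$, under $\langle\cdot\rangle_K$, given the spins outside $\Omega$.

**Lemma 4.**

(a) *$[V]_\Omega$ is a seminorm bounded by $\|V\|$. It does not increase when $\Omega$ is enlarged. It is unchanged if the same site-dependent rotation is applied to $K$ and $V$.*

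(b) *Let $\Omega_1,\dots,\Omega_k$ be at mutual distances greater than $2R$, let $V_i\in\mathcal A_{\Omega_i}$, and let $\mathcal U$ be a contractive word outside these regions. Then*
$$|\langle\overline V_1\cdots\overline V_k\,\mathcal U\rangle_K|\le\prod_i[V_i]_{\Omega_i}.$$

(c) *Let $\Omega_1,\Omega_2\subset\Omega$ be at distance greater than $2R$. Let $f$ be supported in $\Omega$, with $D_fK\in\mathcal A_\Omega$. For $O\in\mathcal A_{\Omega_1}$ (smooth, in the classical case) and $V\in\mathcal A_{\Omega_2}$,*
$$[D_fO]_\Omega\le[O]_{\Omega_1}[V]_{\Omega_2}+\|O\|\,\|D_fK-V\|.$$

*Proof.* Consider the quantum cases. Part (a) follows from the definition.

For (b), use the definition to replace each $\overline V_i$ in turn by a contractive word in $\Omega_i$, at the cost of a factor $[V_i]_{\Omega_i}$. Then apply Hölder's inequality.

For (c), let $\mathcal W$ be a word in $\Omega^c$. Apply $e^{tD_f}$ to every operator in the trace defining $\langle\overline O\,\mathcal W\rangle_K$ and differentiate at $t=0$. This gives the Ward identity
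$$\langle\overline{D_fO}\,\mathcal W\rangle_K=\langle\overline O\;\overline{D_fK}\,\mathcal W\rangle_K .$$
Split $D_fK=V+(D_fK-V)$. The replacement argument bounds the first part by $[O]_{\Omega_1}[V]_{\Omega_2}\|\mathcal W\|_\Omega$. The second part is at most $\|O\|\|D_fK-V\|\|\mathcal W\|_\Omega$.

In the classical case, use the tower property, conditional independence of the separated regions, and the same Ward identity for the conditional measure in $\Omega$. ∎

**Proposition 5.** *Let $L,\delta,b$ be as in Proposition 3, and let $\Omega=\Lambda_{12L}(z)$. Suppose that*
$$\sum_{|x-z|\le12L+R}\|K_x-h_x\|\le\varepsilon_0:=L^{-50}.$$
*Then $[\,j(b\,\mathbf e_3)\,]_\Omega\le C\delta$.*

*Proof.* In the classical case, each conditional measure of $H$ in $\Omega$ satisfies (3.1) with no error. The corresponding measure for $K$ differs from it by $O(\varepsilon_0)$ in total variation, and $\|j(b\mathbf e_3)\|\le CL$. Proposition 3 gives the result.

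Consider the quantum cases. Let $\Omega'=\Lambda_{11L}(z)$, and let $H'$ be the sum of the $h_x$ with $\Lambda_R(x)\subset\Omega'$. In this proof, $\tau_t,\Phi,I,s$ refer to the system $(\mathcal A_{\Omega'},H')$. Its currents $j_e$ agree with those of $H$ on $\operatorname{supp}b$.

For $x\in\Lambda_{10L}(z)$ and $V\in\mathcal A_{\Lambda_{2R}(x)}$, the commutator $[K-H',\tau_tV]$ lies in $\mathcal A_\Omega$ and satisfies
$$\|[K-H',\tau_tV]\|\le C\varepsilon_0e^{|t|}\|V\|.\tag{4.1}$$
Indeed, for $|t|\ge52\log L$ the trivial bound $CL^2\|V\|$ suffices. For smaller $|t|$, (2.2) approximates $\tau_tV$ within $L^{-52}\|V\|$ by an operator supported in $\Lambda_{L/2}(x)$. Only terms $K_y-h_y$ contribute to the commutator with that operator.

Fix a word $\mathcal W$ in $\Omega^c$. We may assume $\|\mathcal W\|_\Omega=1$. There is $\rho\in\mathcal A_{\Omega'}$ with $\|\rho\|_1\le1$ such that
$$\langle T(0)\mathcal W\rangle_K=\operatorname{Tr}(\rho T)\qquad(T\in\mathcal A_{\Omega'}).$$
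This trace is over the Hilbert space of $\Omega'$, which has dimension $d\le n^{|\Omega'|}$. In general $\rho$ is not positive.

**Step 1: $\rho$ is in approximate equilibrium.** Suppose $V_\omega\in\mathcal A_{\Omega'}$ satisfies $[H',V_\omega]=\omega V_\omega$. Put $p(u)=\langle V_\omega(u)T(0)\mathcal W\rangle_K$. Since $V_\omega$ commutes with the factors of $\mathcal W$, the function $p$ is Lipschitz, and almost everywhere
$$p'(u)-\omega p(u)=\langle[K-H',V_\omega](u)\,T(0)\mathcal W\rangle_K .$$
By cyclicity of the trace, $p(0)=\operatorname{Tr}(\rho V_\omega T)$ and $p(1)=\operatorname{Tr}(\rho TV_\omega)$.

The kernel satisfies $(\partial_u+\omega)\hat k_u=-1$ and $\hat k_0=-\hat k_1=\tanh(\omega/2)/\omega$. Hence
$$\int_0^1\hat k_u(\omega)(p'-\omega p)\,du=\int_0^1p\,du-\operatorname{Tr}\big(\rho\,(\Phi(V_\omega)\circ T)\big).$$
Let $V$ be as in (4.1), and sum this identity over the eigencomponents of $\tau_tV$. The left side becomes
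$$\int_0^1\!\!\int k_u(t')\,\langle[K-H',\tau_{t+t'}V](u)\,T(0)\mathcal W\rangle_K\,dt'\,du .$$
By (2.1) and (4.1),
$$\Big|\langle\overline{\tau_tV}\,T(0)\mathcal W\rangle_K-\operatorname{Tr}\big(\rho\,(\Phi(\tau_tV)\circ T)\big)\Big|\le C\varepsilon_0e^{|t|}\|V\|\|T\|.\tag{4.2}$$

Now let $Q=Q_x^a$ with $x\in\Lambda_{10L}(z)$. Take $V=i[H',Q]$, so that $\Phi(V)=s_x^a$. Integrating a derivative in $u$ gives exactly
$$\langle\overline{i[K,\tau_tQ]}\,T(0)\mathcal W\rangle_K=\operatorname{Tr}\big(\rho\,(-i)[\tau_tQ,T]\big).$$
Combining this with (4.1) and (4.2), and taking the supremum over $T$, we get
$$\|\mathfrak D_\rho(t)\|_1\le C\varepsilon_0e^{|t|},\qquad\text{where}\quad\mathfrak D_\rho(t):=i[\tau_tQ,\rho]-(\tau_ts_x^a)\circ\rho .\tag{4.3}$$
For the functional $\operatorname{Tr}(\rho\,\cdot\,)$, condition (3.1) says precisely that $\|\mathfrak D_\rho(0)\|_1\le L^{-20}$ for all $x$ and $a$.

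**Step 2: so is its absolute value.** Since $\mathfrak D_{\rho^*}=\mathfrak D_\rho^*$, the real and imaginary parts of $\rho$ both satisfy (4.3). Take either one, replace its eigenvalues of modulus less than $\varepsilon_0/d$ by $\varepsilon_0/d$, and call the result $\varrho$. This is a change of at most $2\varepsilon_0$ in trace norm. So $\varrho$ satisfies (4.3), and $\|\log|\varrho|\,\|\le CL^2$.

Let $Q=\sum_\omega Q_\omega$ be the decomposition into eigencomponents. Then $s_x^a=\sum_\omega2i\tanh(\omega/2)Q_\omega$. In an eigenbasis of $\varrho$, with eigenvalues $\lambda_k$,
$$\mathfrak D_\varrho(t)_{km}=2i\sum_\omega e^{i\omega t}(Q_\omega)_{km}\frac{\lambda_m-e^\omega\lambda_k}{1+e^\omega}.$$
The same formula holds for $|\varrho|$, with eigenvalues $|\lambda_k|$.

Let $\Pi_\pm$ be the positive and negative spectral projections of $\varrho$. The blocks $\Pi_\pm\mathfrak D_{|\varrho|}\Pi_\pm$ equal $\pm\Pi_\pm\mathfrak D_\varrho\Pi_\pm$, so (4.3) controls them. If $\lambda_k>0>\lambda_m$, then
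$$\frac{|\lambda_m|-e^\omega|\lambda_k|}{\lambda_m-e^\omega\lambda_k}=\tanh\frac{\omega+\log|\lambda_k/\lambda_m|}{2}.$$
Put $N(t)=|\varrho|^{it}\,\Pi_+\mathfrak D_\varrho(t)\Pi_-\,|\varrho|^{-it}$. The formula $\tanh(y/2)=2\int_0^\infty\sin(yt)/\sinh(\pi t)\,dt$ then gives
$$\Pi_+\mathfrak D_{|\varrho|}(0)\Pi_-=\int_0^\infty\frac{N(t)-N(-t)}{i\sinh\pi t}\,dt .$$

We have $\|N(t)\|_1\le C\varepsilon_0e^{|t|}$ and $\|N'(t)\|_1\le CL^2$. Taking the geometric mean of the two resulting bounds, the numerator has trace norm at most $CL(\varepsilon_0te^t)^{1/2}$. The other off-diagonal block is the adjoint of this one. Thus
$$\|\mathfrak D_{|\varrho|}(0)\|_1\le CL\sqrt{\varepsilon_0}=CL^{-24}.$$

**Step 3.** The positive matrices $(|\varrho|\pm\varrho)/4$ therefore define functionals satisfying the hypotheses of Proposition 3. It follows that $|\operatorname{Tr}(\rho\,I(b\mathbf e_3))|\le C\delta$. Apply (4.2) with $t=0$, $T=1$ and $V=j_e^3$, and sum against $b$. This gives $|\langle\overline{j(b\mathbf e_3)}\,\mathcal W\rangle_K|\le C\delta$. ∎

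## 5. From a logarithm to a power

**Proposition 6.** *Let $\ell$ be large and $\Lambda_\ell(z)\cap Y=\emptyset$. Suppose that for $|x-z|\le\ell$,*
$$K_x=\alpha_{U_x}h_x,\qquad\max_{y\in\Lambda_R(x)}|U_x(y)-1|\le C(1+|x-z|)^2\ell^{-2}.$$
*Then $[D_y^ah_z]_{\Lambda_\ell(z)}\le C\ell^{-3/2}$ for all $y$ and $a$.*

*Proof.* By linearity and cyclic symmetry of the axes, it suffices to treat $O=D_y^1h_z\pm iD_y^2h_z$. This element satisfies $D_{\mathbf e_3}O=\mp iO$. Put $m(r)=[O]_{\Lambda_r(z)}$.

Fix a smooth function $\phi$ equal to $1$ on $[-3,3]^2$ and supported in $[-4,4]^2$. For $\ell^{1/60}\le r\le\ell^{1/30}$, let $f=\phi((\cdot-z)/r)\,\mathbf e_3$. Then $D_fO=\mp iO$. The hypothesis gives
$$\|D_fK-D_fH\|+\sum_{|x-z|\le6r}\|K_x-h_x\|\le Cr^4\ell^{-2}\le r^{-50}.$$

A smooth partition of unity writes $\nabla f$ as a sum of boundedly many forms $b\mathbf e_3$ to which Proposition 5 applies with $L=r/20$. The corresponding boxes all lie in $\Omega_2=\Lambda_{5r}(z)\setminus\Lambda_{2r}(z)$. Hence $[D_fH]_{\Omega_2}\le C(\log\ell)^{-1/2}$.

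Lemma 4(c), with $\Omega_1=\Lambda_r(z)$ and $V=D_fH$, now gives
$$m(5r)\le C(\log\ell)^{-1/2}\,m(r)+Cr^4\ell^{-2}.$$
For $\ell\ge e^C$, the coefficient of $m(r)$ is at most $5^{-120}$. Iterate from $r=\ell^{1/60}$, where $m(r)\le C$, until $r$ exceeds $\ell^{1/30}$. This gives
$$m(\ell)\le C\ell^{-2}+C\ell^{4/30-2}\le C\ell^{-3/2}.\qquad∎$$

## 6. Proof of Theorem 1

Let $\ell$ be a large integer. We may assume $d:=\operatorname{dist}(X,Y)>20\ell$, since otherwise the bound is trivial.

Identify SU(2) with the unit quaternions. Fix a pure unit quaternion $\mathbf i$ and let $\Gamma=\{\pm1,\pm\mathbf i\}$. We will prove that, for an absolute constant $C_2$,
$$\sum_{\zeta\in\Gamma}\alpha_\zeta O=0\quad\Longrightarrow\quad|\langle OP\rangle|\le C_2|X|\,\|O\|\|P\|\,e^{-d/\ell}.\tag{6.1}$$
Applied to $O-\alpha_{\mathbf i}O$, this gives the theorem for $U=\mathbf i$. All choices of $\mathbf i$ are conjugate, so the constants below do not depend on it. Every unit quaternion is a product of two pure ones, so the theorem follows.

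Normalize $\|O\|=\|P\|=1$. Imaginary times attached to $O$ and $P$ play no role and are suppressed.

### 6.1. A random gauge transformation

Let $\chi_v=\chi(\cdot-v)$, $v\in\mathbb Z^2$, be a smooth nonnegative partition of unity on $\mathbb R^2$, with $\chi$ supported in $(-1,1)^2$. At each point, the nonzero $\chi_v$ belong to distinct classes $[v]\in(\mathbb Z/2)^2$.

Choose four quaternions $b_{[v]}$ that remain linearly independent over $\mathbb R$ when each is multiplied on the left by any element of $\Gamma$. A generic choice works, because each of the finitely many determinants involved is a nonzero polynomial.

For $\gamma\in\Gamma^{\mathbb Z^2}$ define
$$G_\gamma=\frac{\sum_v\chi_v\gamma_vb_{[v]}}{\big|\sum_v\chi_v\gamma_vb_{[v]}\big|},\qquad g_\gamma=G_\gamma G_{\mathbf 1}^{-1}:\mathbb R^2\to\mathrm{SU}(2).$$
The denominator never vanishes, and there are only finitely many local patterns. So the derivatives of $g_\gamma$ are bounded uniformly in $\gamma$.

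The value $g_\gamma(\xi)$ depends only on the labels $\gamma_v$ with $|v-\xi|<1$. Multiplying these labels by a common $\zeta\in\Gamma$ multiplies $g_\gamma(\xi)$ on the left by $\zeta$. If they all equal $\zeta$, then $g_\gamma(\xi)=\zeta$.

Let $\mathcal X=\{v:\operatorname{dist}(\ell v,X)\le5\ell\}$ and define $\mathcal Y$ in the same way from $Y$. These sets are disjoint. Choose $\gamma$ at random as follows:

* $\gamma=1$ on $\mathcal Y$;
* $\gamma=\zeta$ on $\mathcal X$, for a single uniform $\zeta\in\Gamma$;
* all other labels are independent and uniform.

Put $U(y)=g_\gamma(y/\ell)$. Then $U=\zeta$ on $X$ and $U=1$ on $Y$. By invariance of $h_x$,
$$\alpha_U^{-1}h_x=e^{D_{a_x}}h_x,\qquad a_x(y)=\log\big(U(y)^{-1}U(x)\big)=O(1/\ell)\quad(y\in\Lambda_R(x)).$$

For $t\in[0,1]^{\mathbb Z^2}$, let $t(x)=\sum_vt_v\chi_v(x/\ell)$ and define
$$K(t)=\sum_xe^{t(x)D_{a_x}}h_x+H_Y,\qquad F(t)=Z(t)\,\big\langle\alpha_\zeta^{-1}(O)\,P\big\rangle_{K(t)},$$
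where $Z(t)$ is the partition function of $K(t)$. Let $Z$ be the partition function of $H+H_Y$. Since $K(\mathbf 1)=\alpha_U^{-1}(H+H_Y)$, for every $\gamma$ we have
$$Z(\mathbf 1)=Z,\qquad F(\mathbf 1)=Z\langle OP\rangle.\tag{6.2}$$

The construction has the following property.

> **(∗)** If $\chi_v(x/\ell)\ne0$, then $a_x$ depends only on the labels in $\Lambda_2(v)$. It is unchanged when they are multiplied by a common element of $\Gamma$, and it vanishes when they are all equal.

Let $\Omega_v=\Lambda_{3\ell}(\ell v)$. If $\Omega_v$ meets $X\cup Y$, then $\Lambda_2(v)$ lies in $\mathcal X$ or in $\mathcal Y$, so $K$ does not depend on $t_v$. Thus there is a finite deterministic set $\mathcal V$ such that $K$ depends only on $(t_v)_{v\in\mathcal V}$, and $\Omega_v$ avoids $X\cup Y$ for each $v\in\mathcal V$.

### 6.2. Each block has a small effect

Write $\partial_v=\partial/\partial t_v$. We claim that for all $t$, $\gamma$ and $v\in\mathcal V$,
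$$[\partial_vK(t)]_{\Omega_v}\le\varepsilon:=C\ell^{-1/2},\tag{6.3}$$
where the seminorm is that of $K(t)$. We have
$$\partial_vK=\sum_z\chi_v(z/\ell)V_z,\qquad V_z=e^{t(z)D_{a_z}}D_{a_z}h_z .$$
Fix one of the $O(\ell^2)$ sites $z$ that contribute.

By Taylor's formula,
$$t(x)a_x(y)=\ell^{-1}\mathsf A(x/\ell)(y-x)+O(\ell^{-2}).$$
Here $\mathsf A=-(\sum_wt_w\chi_w)\,g_\gamma^{-1}dg_\gamma$ is bounded and Lipschitz, uniformly in $t$ and $\gamma$.

We remove the value of $\mathsf A$ at $z$ by a gauge transformation. Let $\lambda(y)=\ell^{-1}\mathsf A(z/\ell)(y-z)$. By invariance of $h_x$, the terms of $e^{-D_\lambda}K(t)$ are $\alpha_{U_x}h_x$, where
$$U_x(y)=e^{-\lambda(y)}e^{t(x)a_x(y)}e^{\lambda(x)}=1+O\big((1+|x-z|)^2\ell^{-2}\big)\qquad(|x-z|\le\ell).$$
So Proposition 6 applies to $e^{-D_\lambda}K(t)$. Since $\lambda(z)=0$ and $a_z=O(1/\ell)$,
$$e^{-D_\lambda}V_z=\alpha_{U_z}D_{a_z}h_z=\sum_ya_z(y)\cdot D_yh_z+O(\ell^{-3}).$$
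Proposition 6 and Lemma 4(a) give $[V_z]_{\Omega_v}\le C\ell^{-5/2}$. Summing over $z$ proves (6.3).

Let $v_1,\dots,v_k\in\mathcal V$ be at mutual distances at least $7$. The mixed derivatives of $K$ in these variables vanish, and the boxes $\Omega_{v_i}$ are at mutual distances at least $\ell$. Duhamel's formula and Lemma 4(b) give
$$|\partial_{v_1}\cdots\partial_{v_k}F(t)|\le\varepsilon^kZ(t),\qquad|\partial_v\log Z(t)|\le\varepsilon.\tag{6.4}$$

### 6.3. The expansion

Let $\Delta_vF=F|_{t_v=1}-F|_{t_v=0}$ and $\Delta_S=\prod_{v\in S}\Delta_v$. By (6.2),
$$Z\langle OP\rangle=\sum_{S\subset\mathcal V}\mathbb E_\gamma\,\Delta_SF(\mathbf 0).\tag{6.5}$$
Call two distinct vertices *adjacent* if their distance is at most $4$. Let $\mathcal C^+$ denote the 2-neighbourhood of a set $\mathcal C$. A connected set $\mathcal C\subset\mathcal V$ is *crossing* if $\mathcal C^+$ meets both $\mathcal X$ and $\mathcal Y$.

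**Sets without a crossing component contribute zero.** Let $S$ be such a set. Let $\mathcal N$ be the union of $\mathcal X$ and all the sets $\mathcal C^+$ that meet $\mathcal X$, where $\mathcal C$ runs over the components of $S$. Then $\mathcal N$ is disjoint from $\mathcal Y$. It is also disjoint from the 2-neighbourhoods of the other components.

Multiply all labels in $\mathcal N$ by $\zeta'\in\Gamma$. This preserves the law of $\gamma$ and replaces $\zeta$ by $\zeta'\zeta$. By (∗), it leaves $K(t)$ unchanged whenever $t$ is supported in $S$. Averaging over $\zeta'$ and using the hypothesis of (6.1), we get $\mathbb E_\gamma\Delta_SF(\mathbf 0)=0$.

**Resummation of the other sets.** By inclusion–exclusion,
$$\mathbf 1\{S\text{ has a crossing component}\}=\sum_{k\ge1}(-1)^{k+1}\sum_{\{\mathcal C_1,\dots,\mathcal C_k\}}\mathbf 1\{\text{each $\mathcal C_i$ is a component of }S\}.$$
The inner sum runs over families of disjoint, mutually non-adjacent crossing sets.

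Fix such a family, with union $\mathcal C$, and sum $\Delta_SF(\mathbf 0)$ over the sets $S$ it allows. The result is $\Delta_{\mathcal C}F$, evaluated with $t=0$ on the outer neighbours of $\mathcal C$ and $t=1$ at all remaining vertices.

At most $81|\mathcal C|$ coordinates of $t$ differ from $1$ in this expression. So (6.2) and (6.4) give $Z(t)\le Ze^{81\varepsilon|\mathcal C|}$ throughout.

Some residue class modulo $7\mathbb Z^2$ contains at least $|\mathcal C|/49$ vertices of $\mathcal C$. Write the differences at these vertices as integrals of derivatives and apply (6.4). Each remaining difference costs a factor $2$. For $\varepsilon\le1$ we obtain
$$|\Delta_{\mathcal C}F|\le Z\,\vartheta^{|\mathcal C|},\qquad\vartheta=2e^{81\varepsilon}\varepsilon^{1/49}.$$
Therefore (6.5) gives
$$|\langle OP\rangle|\le\sum_{k\ge1}\frac{\Sigma^k}{k!}=e^\Sigma-1,\qquad\Sigma=\sum_{\mathcal C\text{ crossing}}\vartheta^{|\mathcal C|}.$$

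A crossing set contains one of the at most $225|X|$ vertices $v$ with $\operatorname{dist}(\ell v,X)\le7\ell$. It also satisfies $4|\mathcal C|\ge d/\ell-14$. The adjacency graph has degree at most $80$, so at most $(80e)^m$ connected sets of size $m$ contain a given vertex.

For large $\ell$ we have $80e\,\vartheta\le e^{-4}$. Hence
$$\Sigma\le450\,e^{14}\,|X|\,e^{-d/\ell}.$$
Since also $|\langle OP\rangle|\le1$, we conclude that $|\langle OP\rangle|\le2\Sigma$. This is (6.1).

Every requirement on $\ell$ had the form $\ell\ge e^C$, with $C$ at most a fixed power of $J$. So $\ell=\lceil\exp(J^{C_0})\rceil$ is admissible for a suitable $C_0$, and Theorem 1 is proved. ∎
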